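\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Periodic orbit sum rules for dispersing billiards:\\
Exponential convergence of cycle expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf keywords:} cycle expansions, dynamical zeta functions, sum rules,
dispersing billiards, Lorentz gas.

\begin{abstract}
We prove the periodic orbit sum rules for planar dispersing billiards with finite
horizon, with or without corners, and show that their cycle expansions converge
exponentially, as does the expansion of the Lyapunov exponent. No finite grammar
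is assumed. For the Lorentz gas we also prove the Hannay--Ozorio de Almeida sum
rule with an exponentially small error, a strip of analyticity for the zeta
function of the flow, and the cycle formula for the diffusion constant.
\end{abstract}

\section{Introduction}

A cycle expansion expresses a chaotic average as a series over periodic orbits.
Its usefulness rests on the dynamical zeta function being analytic beyond its
leading zero. Nielsen, Dahlqvist and Cvitanovi\'c~\cite{NDC} observed that in a
billiard the invariant measure is explicit, so that each observable should give
an exact sum rule. They checked such rules numerically for three overlapping
disks and used one of them to accelerate the expansions. Their derivation is
formal. It takes for granted that the expansions converge to the phase space
averages, and it offers the gain $1/N$ of the acceleration as a guess.

The required analyticity is known for smooth hyperbolic systems~\cite{PP}, for
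piecewise expanding interval maps~\cite{BK}, and for open billiards without
grazing trapped orbits~\cite{CP,DSW}. The continuous time sum rule of Hannay and
Ozorio de Almeida~\cite{HOA} is likewise a theorem for smooth hyperbolic
flows~\cite{PS}. In a closed dispersing billiard, tangencies and corners prune the
symbolic dynamics at all lengths. Correlations still decay
exponentially~\cite{Young,Chernov,DST,BDL}, but zeta functions are listed as an
open problem in ref.~\cite{BDL}. The thermodynamic formalism of
refs.~\cite{BD20,BD22,CD} gives equilibrium states and bounds on the growth of
the number of orbits, but no asymptotic formula for stability weighted cycle
sums. The closest work we know is by Kangabire~\cite{Kang}. He computes the
contribution of a cycle with one grazing point to a regularised trace at bounded
times, and notes the additional difficulty of long orbits.

Here we treat long orbits. The basic result is that the inverse stabilities of
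the points of period $n$ add up to $1+O(\theta^n)$ with $\theta<1$, and that these
weights reproduce the Liouville measure to the same accuracy. The theorem covers
the three-disk table of ref.~\cite{NDC}.

The proof regards the cycle sum as the value at the origin of the probability
density of the displacement $f^n(y)-y$. Mixing determines the average of this
density over an exponentially small disc. We show that the density is almost
constant on the disc. Deducing orbit counts from mixing goes back to
Margulis~\cite{Margulis}, and smoothed kernels are a standard route to
traces~\cite{Liverani}. The new step is a bound on the total weight of the orbits
that pass close to a singularity. These orbits need not be shadowed by any
appreciable volume of phase space, so mixing says nothing about them.

Section~\ref{s:def} fixes the notation and lists the mixing theorems we use, and
sect.~\ref{s:res} states the results. Orbits close to the singularities are
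estimated in sect.~\ref{s:sing}, and the sum rules are derived in
sect.~\ref{s:proof}. Section~\ref{s:acc} returns to the acceleration scheme. The
appendices contain the geometric estimates.

\section{Periodic orbit averaging}
\label{s:def}

A {\em scatterer} is a compact convex set with $C^3$ boundary of curvature $K>0$.
A {\em dispersing table} $Q$ is the closure of a bounded connected component of
the complement of finitely many scatterers, in the plane or on a flat torus.
Scatterers may overlap, but a point of $\partial Q$ lies on at most two of them,
and their boundaries then cross transversally at a {\em corner}. We assume finite
horizon: straight segments in $Q$ have bounded length. A table without corners is
called {\em smooth}; this is the periodic Lorentz gas. Trajectories on a torus are
lifted to the plane, where translates count as different scatterers.

The collision map $f$ preserves the normalised area $\mu$ in the Birkhoff
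coordinates $x=(r,\sin\vp)$. Here $r$ is arclength on the oriented boundary
$\partial Q$, and $\vp$ is the angle to the normal $\nn$ pointing into $Q$. We
write $\av{a}=\int a\,d\mu$. The free flight time is $\tau$.

A {\em cycle} is a periodic orbit without tangencies or corner hits. Cycles are
hyperbolic, hence countable. We cut $\partial Q$ at the corners, and at finitely
many further points lying on no cycle, into {\em walls} along which $\nn$ turns by
less than $\pi/4$. The ends of the walls are {\em vertices}. The phase space $M$ is
then a finite union of rectangles, which we place in $\mathbb R^2$ at unit distance
or more from each other. Orbits that meet a vertex or a tangency are discarded;
they have measure zero.

For $0<\kappa<1$, let $\|a\|_\kappa$ be the least constant that bounds $|a|$ and
satisfies $|a(x)-a(x')|\le\|a\|_\kappa\,\kappa^k$ whenever $x$ and $x'$ hit the same
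walls at times $-k,\dots,k$. By Lemma~\ref{l:two}(c) below, every H\"older
function of finitely many successive collisions has finite norm for some $\kappa$.
The flight time and the momentum transfer $2\cos\vp$ are examples.

We also consider the unbounded observable $u(x)$, the logarithm of the factor by
which the unstable wave front spreads during the flight from $x$. Its mean
$\av{u}$ is the Lyapunov exponent per collision~\cite[ch.~3]{CM}.

A prime cycle $p$ has $n_p$ collisions, period $T_p$ and expanding eigenvalue
$\Lambda_p$. The sum of $a$ along it is $A_p$; for $a=u$ this is $\log|\Lambda_p|$.
The dynamical zeta function and the cycle sums are
\begin{equation}
1/\zeta(z,s,\beta)=\prod_p\Big(1-\frac{z^{n_p}e^{\beta A_p-sT_p}}{|\Lambda_p|}\Big),
\qquad
Z_n(a)=\sum_{f^nx=x}\frac{a(x)}{|\Lambda(x)|},
\end{equation}
where $\Lambda(x)$ is the expanding eigenvalue of $Df^n(x)$. We abbreviate
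$\zeta(z)=\zeta(z,0,0)$.

Cycle expansions truncated at length $N$ are obtained by keeping the powers
$z^0,\dots,z^N$ and then setting $z=1$. Applied to $1/\zeta$,
$-\partial_\beta(1/\zeta)$ and $-\partial_\beta^2(1/\zeta)$ at $s=\beta=0$, this
defines $1/\zeta_N$, $\av{A}_N$ and $\av{A^2}_N$. For $a=1$ and $a=\tau$ we write
$\av{n}_N$ and $\av{T}_N$ in place of $\av{A}_N$.

Besides elementary billiard geometry, we use three published results. In each,
$\theta_0<1$ and the constant $C$ depend only on the table.

\begin{itemize}
\item[(M1)] On a dispersing table, Lipschitz functions satisfy~\cite{Young,Chernov,DST}
\[
|\av{F\cdot F'\circ f^n}-\av{F}\av{F'}|\le C\theta_0^n\|F\|_{\rm Lip}\|F'\|_{\rm Lip}.
\]
(This dependence on $F,F'$ follows from any bound $O(\theta_0^n)$ by the uniform
boundedness principle.)
\item[(M2)] On a smooth table the same bound, with $\theta_0^t$, holds for the flow
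$\Phi_t$ and its Liouville measure~\cite[Cor.~1.3]{BDL}.
\item[(M3)] On a smooth table, let $F_0,F_1,F_2$ be $\frac12$-H\"older on each domain
of continuity of $f$, with norms at most $1$. Then for $0\le j\le n$~\cite[sect.~7.7]{CM}
\[
|\av{F_0\cdot F_1\circ f^j\cdot F_2\circ f^n}-\av{F_0}\av{F_1}\av{F_2}|
\le C\theta_0^{\min(j,n-j)}.
\]
\end{itemize}

\section{Sum rules for dispersing billiards}
\label{s:res}

\begin{theorem}\label{t:map}
For every dispersing table and every $\kappa<1$ there are $C$ and $\theta<1$ such
that, for all $n\ge1$,
\begin{equation}\label{e:main}
|Z_n(a)-\av{a}|\le C\theta^n\|a\|_\kappa,\qquad |Z_n(u)-\av{u}|\le C\theta^n .
\end{equation}
The function $1/\zeta(z)$ is holomorphic in $|z|<1/\theta$, and its only zero there
is a simple zero at $z=1$. If $\theta<\vartheta<1$, and either $\|a\|_\kappa<\infty$
or $a=u$, then
\begin{equation}\label{e:trunc}
1/\zeta_N=O(\vartheta^N),\qquad
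\frac{\av{A}_N}{\av{n}_N}=\av{a}+O(\vartheta^N),\qquad
\frac{\av{A}_N}{\av{T}_N}=\frac{\av{a}}{\av{\tau}}+O(\vartheta^N).
\end{equation}
\end{theorem}

The first formula in (\ref{e:trunc}) is the flow conservation rule. The choices
$a=\tau$ and $a=2\cos\vp$ give the mean free flight rule and the pressure rule of
ref.~\cite{NDC}, with limits $\pi|Q|/|\partial Q|$ and $\pi/2$. Three disks of unit
radius with centres a distance $R$ apart enclose a dispersing table whenever
$\sqrt3<R<2$.

\begin{theorem}\label{t:flow}
Let the table be smooth.
\begin{itemize}
\item[(i)] For every $\kappa<1$ there are $C,c>0$ such that, for all $t\ge0$ and all
intervals $I\subset[t,t+1]$,
\begin{equation}\label{e:hoa}
\bigg|\sum_{p,\ \ell\ge1:\ \ell T_p\in I}\frac{A_p}{|\Lambda_p|^{\ell}}
-|I|\,\frac{\av{a}}{\av{\tau}}\bigg|\le Ce^{-ct}\|a\|_\kappa .
\end{equation}
\item[(ii)] The function $1/\zeta(1,s,0)$ extends holomorphically to a half plane
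$\operatorname{Re}s>-c$, with $c>0$. Its only zero there is a simple zero at $s=0$.
\item[(iii)] Let $a$ be a Cartesian component of the displacement during one flight,
and let $D=\sum_{j\in\mathbb Z}\av{a\cdot a\circ f^j}/(2\av{\tau})$ be the diffusion
constant in that direction. Then, for some $\vartheta<1$,
\[
\frac{\av{A^2}_N}{2\av{T}_N}=D+O(\vartheta^N).
\]
\end{itemize}
\end{theorem}

For $a=\tau$, (\ref{e:hoa}) is the Hannay--Ozorio de Almeida rule, valid down to
exponentially short windows of periods. Part (iii) justifies the diffusion formula
of ref.~\cite{CEG}.

\section{Orbits close to the singularities}
\label{s:sing}

From now on $C$ and $c$ are positive constants that depend only on the table and on
parameters already fixed.

\subsection{Weights and itineraries}

The $j$th collision of an orbit has position $q_j$, outgoing velocity $v_j$, angle
$\vp_j$ and curvature $K_j$. It is followed by flight $j$, of length $\tau_j$, and
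$t_n=\tau_0+\dots+\tau_{n-1}$. An {\em $n$-itinerary} $w$ lists the walls hit at times
$0,\dots,n$, up to a lattice translation. The points with itinerary $w$ form an open
set $[w]$. Each wall has at most $J$ successors, for some $J\ge2$.

A transverse Jacobi field $(\xi,\dot\xi)$ is carried from just after collision $0$ to
just before collision $n$ by
\[
N_n=\mat{1}{\tau_{n-1}}{0}{1}\mat{1}{0}{2K_{n-1}/\cos\vp_{n-1}}{1}\cdots
\mat{1}{0}{2K_1/\cos\vp_1}{1}\mat{1}{\tau_0}{0}{1}.
\]
In Birkhoff coordinates~\cite[chs.~2, 3]{CM},
\begin{equation}\label{e:Df}
Df^n=(-1)^n\mat{1/\cos\vp_n}{0}{K_n}{\cos\vp_n}N_n\mat{\cos\vp_0}{0}{K_0}{1/\cos\vp_0}.
\end{equation}
Let $B_n$ be the upper right entry of $N_n$. Define
\[
g_n=\frac1{1+2K_{\min}B_n},\qquad G(y)=f^ny-y,\qquad
\Delta_n=|\det DG|=|2-\operatorname{tr}Df^n| .
\]
The first two lemmas are proved in appendix~\ref{a:geom}.

\begin{lemma}\label{l:wt}
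There are an integer $L$ and $\lambda<1$ with the following properties.
\begin{itemize}
\item[(a)] $g_n\le C\lambda^n$ and $g_{n+m}(x)\le g_n(x)g_m(f^nx)$. If $n,m\ge L$, then
also $g_{n+m}(x)\le C\cos\vp_n\,g_n(x)g_m(f^nx)$.
\item[(b)] $g_n\le C^n\prod_{j=L}^{n-L}(\cos\vp_j)^{1/L}$.
\item[(c)] For large $n$, $1/\Delta_n\le Cg_n$. At a fixed point of $f^n$,
$1/|\Lambda|=(1+O(\lambda^n))/\Delta_n$.
\item[(d)] $\av{1/g_n}\le CJ^n$.
\end{itemize}
\end{lemma}

For two orbits with the same $n$-itinerary, let $\delta q_j$ and $\delta v_j$ be the
differences of their positions and velocities, and put
\[
d_j=|\delta q_j|+|\delta v_j|,\qquad E_j=\delta q_j\cdot\delta v_j .
\]
The quantity $E_j$ is a finite difference version of the familiar increasing
quadratic form of hyperbolic billiards~\cite{Markarian}.

\begin{lemma}\label{l:two}
After increasing $\lambda<1$, there is $\alpha_0\in(0,1)$ such that
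\begin{itemize}
\item[(a)] $E_{j+1}-E_j\ge c\,(\tau_j|\delta v_j|^2+\cos\vp_{j+1}|\delta q_{j+1}|^2)$;
\item[(b)] $d_{j+1}\le C\min\{d_j/\cos\vp_{j+1},\ d_j^{1/2}\}$;
\item[(c)] $E_j\le C\lambda^{n-j}$ and $d_j\le C(\max\{E_j,0\}+\lambda^j)^{\alpha_0}$.
\end{itemize}
\end{lemma}

Two fixed points of $f^n$ with the same itinerary have $E_n=E_0$, so they coincide
by (a). Each itinerary therefore carries at most one fixed point.

For $Y\subset M$ we set
\[
W_n(Y)=\sum_{w}\ \sup_{Y\cap[w]}g_n,\qquad W_n=W_n(M),\qquad
W_n^*=\max_{i+j\le n}W_iW_j ,
\]
with the sum over $n$-itineraries and $\sup\emptyset=0$. Then $W_{n+m}\le W_nW_m$, and
$Z_n(1)\le CW_n$ for large $n$. The next lemma, proved in appendix~\ref{a:small},
says that little weight issues from a small set. Diameters are measured with $d_0$.

\begin{lemma}\label{l:small}
There are $c_1,\alpha_1\in(0,1)$ such that, if $\delta$ is small and $Y$ is a set of
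diameter at most $\delta$ on one wall, then $W_m(Y)\le C\delta^{\alpha_1}$ for
$m=\lfloor c_1\log(1/\delta)\rfloor$.
\end{lemma}

\subsection{The weight of irregular orbits}

Fix $b\ge2/(\alpha_0\alpha_1)$, and let $\eta>0$ be small. A flight is {\em
$\eta$-regular} if
\begin{itemize}
\item both its ends are at distance at least $\eta$ from the vertices;
\item $\cos\vp\ge\eta$ at both ends;
\item it stays at distance at least $\eta^b$ from all scatterers except the two it joins.
\end{itemize}
Since corners are transversal, a boundary point at distance $\eta$ or more from the
vertices is at distance at least $c\eta$ from every other scatterer. In particular a
regular flight has length at least $c\eta$.

By (\ref{e:Df}), the entries of $-Df$ on a regular flight lie between $c\eta$ and
$C\eta^{-2}$, and their derivatives are at most $\eta^{-C}$. Moving the initial
point continuously, we obtain $b_0$ such that:
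\begin{itemize}
\item[(R)] If the flight from $x$ is $\eta$-regular and $|y-x|\le\eta^{b_0}$, then the
flight from $y$ is $\eta/2$-regular and ends on the same wall.
\end{itemize}

Put $k=\lceil b_1\log(1/\eta)\rceil$. We take $b_1$ so large that
$\lambda^k\le\eta^b$, and that $k$ exceeds the number $m$ of Lemma~\ref{l:small} for
all $\delta\ge\eta^b$. Let $Y_n(\eta)$ be the set of points for which some flight $j$
with $k\le j<n-k$ is not $\eta$-regular. Let $\alpha=\min\{\frac12,\alpha_0\alpha_1\}$.

\begin{lemma}\label{l:bad}
$W_n(Y_n(\eta))\le Cn\,\eta^\alpha\,W_n^*$.
\end{lemma}

\begin{proof}
Fix the irregular flight $j$. There are three cases.

{\em Near tangency at a collision.} If $\cos\vp_i<\eta$ for $i=j$ or $j+1$, then
Lemma~\ref{l:wt}(a) bounds the total weight by $C\eta W_iW_{n-i}$.

{\em Collision near a vertex.} Suppose collision $i=j$ or $j+1$ is within $\eta$ of a
vertex. Fix the itinerary up to time $i$, and fix the vertex. Any two such orbits
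have $E_i\le4\eta$. By Lemma~\ref{l:two}(c), their $i$th collisions form a set $Y$ of
diameter at most $C\eta^{\alpha_0}$. Now use $g_n\le g_i\,g_m\,g_{n-i-m}$ on the three
successive parts of the orbit, with Lemma~\ref{l:small} for the middle part. The
total weight is at most $C\,W_i\,\eta^{\alpha_0\alpha_1}\,W_{n-i-m}$.

{\em Near miss.} In the remaining case the flight passes within $\eta^b$ of a third
scatterer $O$, while its ends are at distance at least $c\eta$ from $O$. The point
of the flight closest to $O$ is then $X=q_j+\ell v_j$ with $\ell\ge c\eta$. It lies
within $\eta^b$ of a point $P\in\partial O$ whose tangent is parallel to $v_j$.

Fix the itinerary up to time $j$. Sort the flights into $O(1/\eta)$ classes by
recording $O$, the side on which it is passed, and an arc of length $c'\eta$
containing $v_j$. Take two flights in one class. The chord $P-P'$ has length at most
$C|\delta v_j|$. Its direction is within an angle $C|\delta v_j|$ of $v_j+v_j'$, which
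is orthogonal to $\delta v_j$. Hence
\[
E_j=(X-X')\cdot\delta v_j-\tfrac12(\ell+\ell')|\delta v_j|^2
\le C\eta^b+C|\delta v_j|^3-c\eta|\delta v_j|^2\le C\eta^b ,
\]
provided $c'$ is small. Each class therefore has diameter at most
$C\eta^{b\alpha_0}$. As in the previous case, the total weight is at most
$C\eta^{-1}\eta^{b\alpha_0\alpha_1}W_n^*\le C\eta W_n^*$.

Summing over $j$ completes the proof.
\end{proof}

\subsection{Regular orbits}

\begin{lemma}\label{l:cont}
There is $b_2$ with the following property. Let $n\le1/\eta$ be large, and let the
first $n$ flights of $x$ be $\eta$-regular. If $|\omega-G(x)|\le\eps\le\eta^{b_2}$,
then there is a point $y$ with $G(y)=\omega$, with the same $n$-itinerary as $x$, and
with $\eta/2$-regular flights, such that
\[
\max_{0\le j\le n}|f^jy-f^jx|\le\eps\eta^{-b_2},\qquad
\Big|\log\frac{\Delta_n(y)}{\Delta_n(x)}\Big|\le\eps\eta^{-b_2}.
\]
\end{lemma}

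\begin{proof}
On an $\eta/2$-regular flight, $-Df$ has determinant $1$ and entries
$m_{ij}\in[\eta^C,\eta^{-C}]$. For a tangent vector $V=(V^1,V^2)$ put
$\mathcal E(V)=V^1V^2$. One step increases $\mathcal E$ by
\[
m_{11}m_{21}(V^1)^2+2m_{12}m_{21}V^1V^2+m_{12}m_{22}(V^2)^2 .
\]
This form is positive definite, with determinant $m_{12}m_{21}$, so it is at least
$\eta^C|V|^2$. Thus the vectors $V_j=Df^jV_0$ satisfy
\[
\eta^C\sum_{j=0}^n|V_j|^2\le\mathcal E(V_n)-\mathcal E(V_0)
\le|V_n-V_0|\,(|V_0|+|V_n|) .
\]
It follows that $\max_j|V_j|\le\eta^{-C}|DG\,V_0|$.

Starting at $x$, lift the segment from $G(x)$ to $\omega$ by the local diffeomorphism
$G$. While the flights are $\eta/2$-regular, each point of the orbit moves by at
most $\eps\eta^{-C}$. If $b_2$ is large this is less than $\eta^{b_0}$, so by (R) the
lift extends over the whole segment.

Finally, $|\operatorname{tr}Df^n|$ is a sum of products of $n$ positive entries. The
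logarithm of each entry changes by at most $\eps\eta^{-C}$. Since $n\le1/\eta$ and
the trace is large, the bound on $\Delta_n$ follows.
\end{proof}

The two preceding lemmas force the total weight to grow subexponentially. For smooth
tables a sharper statement of this kind is in ref.~\cite{BD22}. The following
argument also covers corners.

\begin{lemma}\label{l:press}
$W_n^*\le e^{o(n)}$.
\end{lemma}

\begin{proof}
The limit $P=\lim n^{-1}\log W_n$ exists by submultiplicativity. It suffices to
exclude $P>0$. Take $\eta=e^{-\sigma n}$, with $\sigma$ so small that
$n'=n-2k\ge n/2$.

Suppose the first $n'$ flights of $x$ are $\eta$-regular. The diagonal entries of
$N_{n'}$ are at most $B_{n'}/\tau_0$ and $B_{n'}/\tau_{n'-1}$, so (\ref{e:Df}) gives
$\Delta_{n'}(x)\le C\eta^{-2}/g_{n'}(x)$. Apply Lemma~\ref{l:cont} with
$\eps=\eta^{b_2}$. Within the $n'$-itinerary of $x$, the points where
$\Delta_{n'}\le e\Delta_{n'}(x)$ are mapped by $f^{n'}-1$ onto a set containing a disc
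of radius $\eps$. This itinerary therefore has area at least $\eta^Cg_{n'}(x)$.

Different itineraries are disjoint, and each is the middle part of at most $CJ^{2k}$
itineraries of length $n$. Hence $W_n(M\setminus Y_n(\eta))\le\eta^{-C}$, and
Lemma~\ref{l:bad} gives
\[
W_n\le e^{C\sigma n}+Cne^{-\alpha\sigma n}W_n^* ,
\]
with $C$ independent of $\sigma$. If $P>0$, this implies
$P\le\max\{C\sigma,P-\alpha\sigma\}$, which is false for small $\sigma$.
\end{proof}

\section{From mixing to cycle sums}
\label{s:proof}

In this section $5k\le n\le1/\eta$. Factors written $e^{o(n)}$ do not depend on $\eta$.

\subsection{The density of the displacement}

We first cut off the initial points whose nearby collisions are irregular. Let $U$ be
the set of points whose flights $-k,\dots,k$ are $2\eta$-regular and for which
$\prod_{|j|\le k+1}\cos\vp_j\ge\eta^{b_3}$.

\begin{lemma}\label{l:U}
The exponent $b_3$, and a radius $\varrho=\eta^{b_4}\le\eta^3$, can be chosen so that:
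\begin{itemize}
\item[(a)] $\mu(M\setminus U)\le C\eta^\alpha$ and $Z_n(1_{M\setminus U})\le e^{o(n)}\eta^\alpha$.
\item[(b)] If $x\in U$ and $|y-x|\le\varrho$, then the flights $-k,\dots,k$ of $y$ are
$\eta$-regular and join the same walls as those of $x$. Moreover
$|f^jy-f^jx|\le\eta^3$ for $-k\le j\le k+1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A given flight is irregular with probability $O(\eta)$. This is clear for the
first two conditions. In a near miss, the line of flight is within $O(\eta^b)$ of a
tangent to one of boundedly many scatterers. Such lines have measure $O(\eta^b)$ for
the invariant measure on lines, which is $dr\,d\sin\vp$. Irregular flights thus
contribute $O(k\eta)$ to $\mu(M\setminus U)$.

A cycle with an irregular flight can be started so that this flight has index
$\lfloor n/2\rfloor$. Such cycles contribute at most
$CnW_n(Y_n(2\eta))\le e^{o(n)}\eta^\alpha$.

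Suppose instead that the product condition fails. On the $m=2(k+1+L)$ flights centred
at $x$, Lemma~\ref{l:wt}(b) gives $g_m\le C^m\eta^{b_3/L}$. Choose $b_3$ so that this
is at most $\eta J^{-m}$. These points have measure $O(\eta)$ by Lemma~\ref{l:wt}(d),
and their cycle weight is at most $C\eta W_{n-m}$.

(b) Apply (R) and Lemma~\ref{l:two}(b) inductively, forwards and, by time reversal,
backwards. The distances remain below
$C^k\eta^{-b_3}\varrho^{1/2}\le\eta^{-C}\varrho^{1/2}$, which is as small as required
when $b_4$ is large.
\end{proof}

Put
\[
\chi(y)=\max\{0,\,1-2\operatorname{dist}(y,U)/\varrho\},\qquad
\eps=\varrho^2\eta^{b_2+1}.
\]
Let $\rho\ge0$ be a smooth function of integral $1$ supported in the unit disc, and
let $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$. The following comparison is the centre of
the proof.

\begin{proposition}\label{p:comp}
Suppose that $|h|\le1$, and that
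$|h(y)-h(y')|\le\varrho^{-2}\max_{0\le j\le n}|f^jy-f^jy'|$ whenever $y$ and $y'$ have
the same $n$-itinerary. Then
\[
\Big|Z_n(h)-\int_M\chi(y)h(y)\,\rho_\eps(f^ny-y)\,dy\Big|\le e^{o(n)}\eta^\alpha .
\]
\end{proposition}

\begin{proof}
By the area formula the integral equals $\int\rho_\eps(\omega)S(\omega)\,d\omega$, where
\[
S(\omega)=\sum_{G(y)=\omega}\frac{\chi(y)h(y)}{\Delta_n(y)} .
\]
Lemmas~\ref{l:wt}(c), \ref{l:press} and \ref{l:U}(a) give
$|Z_n(h)-S(0)|\le e^{o(n)}\eta^\alpha$. It remains to compare $S(\omega)$ with $S(0)$
for $|\omega|\le\eps$.

If $\chi(y)>0$ and $G(y)=\omega$, both $y$ and $f^ny$ are within $\varrho$ of $U$. The
first $k$ and the last $k$ flights of $y$ are therefore $\eta$-regular.

We claim that an itinerary contains at most one solution of $G(y)=\omega$ whose first
and last flights are $\eta/2$-regular. Let $y,y'$ be two such solutions. The
differences $\delta r_n$ and $\delta r_0$ are equal, so Lemma~\ref{l:two}(a) gives
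\[
E_n-E_0\ge c\eta(|\delta v_0|^2+|\delta q_n|^2)\ge c\eta|y-y'|^2 .
\]
On the other hand, $E_n$ is obtained from $E_0$ by translating both points by
$\omega$. On the convex part $\{\cos\vp\ge\eta/2\}$ of a rectangle, the functions $q$
and $v$ have first derivatives $O(\eta^{-1})$ and second derivatives $O(\eta^{-3})$,
and the derivatives of $q$ are bounded. Hence
$|E_n-E_0|\le C\eta^{-3}\eps|y-y'|^2$. Since $\eps\le\eta^6$, we get $y=y'$.

Now compare the terms of $S(0)$ and $S(\omega)$ that belong to one itinerary $w$.
Suppose one of them is nonzero and comes from an orbit all of whose flights are
$\eta$-regular. Lemma~\ref{l:cont} continues this orbit to a solution of the other
equation. By the claim, no other solution in $[w]$ can contribute. The values of
$\chi$, $h$ and $\log\Delta_n$ change by $O(\eta)$, so the two terms differ by at most
$C\eta\sup_{[w]}g_n$. Otherwise, every nonzero term comes from a point of
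$Y_n(\eta)$. Summing over $w$,
\[
|S(\omega)-S(0)|\le C\eta W_n+CW_n(Y_n(\eta))\le e^{o(n)}\eta^\alpha .\qedhere
\]
\end{proof}

\subsection{Averages for the map}

Let $|a|\le1$, and put
$\osc(a)=\sup\{|a(y)-a(x)|:x\in U,\ |y-x|\le\varrho\}$. The smoothed observable
$\tilde a=a*\rho_\varrho$ has Lipschitz constant $O(1/\varrho)$, and differs from $a$
on $U$ by at most $\osc(a)$. By Lemma~\ref{l:U}(a),
\begin{equation}\label{e:smooth}
Z_n(|a-\tilde a|)+|\av{a}-\av{\chi\tilde a}|\le e^{o(n)}(\osc(a)+\eta^\alpha).
\end{equation}

Choose $\tilde\chi$ with Lipschitz constant $4/\varrho$, equal to $1$ within
$3\varrho/4$ of $U$ and to $0$ beyond distance $\varrho$. Put
$F_\nu=\chi\tilde a\,e^{-i\nu\cdot y}$ and $F'_\nu=\tilde\chi\,e^{i\nu\cdot y}$.
Fourier inversion gives
\begin{equation}\label{e:fourier}
\int\chi\tilde a\,\rho_\eps(f^ny-y)\,dy
=\frac{|M|}{(2\pi)^2}\int\hat\rho(\eps\nu)\av{F_\nu\cdot F'_\nu\circ f^n}d\nu ,
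\end{equation}
where $|M|$ is the area of $M$. If the correlation is replaced by
$\av{F_\nu}\av{F'_\nu}$, the right side becomes exactly $\av{\chi\tilde a}$. Both
functions have Lipschitz norm $O(|\nu|+1/\varrho)$, so by (M1) the replacement costs
$O(\eps^{-4}\theta_0^n)$. Together with Proposition~\ref{p:comp} this yields
\begin{equation}\label{e:master}
|Z_n(a)-\av{a}|\le e^{o(n)}(\osc(a)+\eta^\alpha)+\eta^{-C}\theta_0^n .
\end{equation}
If $\|a\|_\kappa\le1$, then $\osc(a)\le\kappa^k$ by Lemma~\ref{l:U}(b). The choice
$\eta=e^{-\sigma n}$, with $\sigma$ small and fixed, makes every term exponentially
small. This proves the first bound in (\ref{e:main}) for large $n$. The remaining $n$
involve only finitely many cycles.

For the Lyapunov exponent, put $u_k=\log(B_{k+1}/B_k)\circ f^{-k}$. Consider the Jacobi
fields with $\xi,\dot\xi\ge0$ just after collision $-k$. Their ratios
$\xi(t_1)/\xi(0)\ge1$ lie between those of the two basis fields. The Wronskian of
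the basis fields is $1$, so this interval has length at most $\tau_0/B_k$. Thus $u_k$
converges to $u\ge0$, and $|u-u_k|\le C\lambda^k$.

The entry $B_k$ is a polynomial of degree less than $2k$, with positive coefficients,
in the quantities $\tau_j$ and $K_j/\cos\vp_j$. In the situation of
Lemma~\ref{l:U}(b) each of these changes by a factor $1+O(\eta)$. Hence
$\osc(u)\le C(\lambda^k+k\eta)$.

We apply (\ref{e:master}) to $\min\{u,R\}/R$ with $R=3n\log J$, and check that the
truncation is harmless. A fixed point with $u>R$ has $R<u\le\log|\Lambda|$, so all such
points together contribute at most $CJ^nRe^{-R}$ to $Z_n(u)$. On the other side, a
flight of length $\tau$ leaves the curvature $\dot\xi/\xi$ below $1/\tau$, and a
collision adds $2K/\cos\vp$ to it. One of any $L$ successive flights has length
bounded below (appendix~\ref{a:geom}). Therefore
$e^u\le C\sum_{j=-L}^01/\cos\vp_j$, which is integrable, and
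$\av{\max\{u-R,0\}}\le Ce^{-R}$. This proves the second bound in (\ref{e:main}).

Increase $\theta$ so that (\ref{e:main}) also applies to $\tau$. The functions
\[
H(z)=-\sum_{n\ge1}\frac{z^n}{n}(Z_n(1)-1),\qquad
H_a(z)=\sum_{n\ge1}z^n(Z_n(a)-\av{a})
\]
are holomorphic in $|z|<1/\theta$. At $s=\beta=0$ we have, as power series in $z$,
\begin{equation}\label{e:gen}
1/\zeta=(1-z)e^{H},\qquad
-\partial_\beta(1/\zeta)=\frac1\zeta\sum_{n\ge1}z^nZ_n(a)
=e^{H}\big(\av{a}z+(1-z)H_a\big).
\end{equation}
Cauchy's estimates now give $1/\zeta_N=O(\vartheta^N)$ and
$\av{A}_N=e^{H(1)}\av{a}+O(\vartheta^N)$. Since $e^{H(1)}\ne0$, Theorem~\ref{t:map}
follows. \qed

\subsection{Averages for the flow}

Now the table is smooth, so $\tau\ge\tau_{\min}>0$. Let $\|a\|_\kappa\le1$, and let
$\psi$ have Lipschitz norm at most $1$ and support in $[-\tau_{\min}/4,\tau_{\min}/4]$.
We first show that
\begin{equation}\label{e:flowsmooth}
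\sum_nZ_n\big(a\,\psi(t_n-t)\big)=\frac{\av{a}}{\av{\tau}}\int\psi+O(e^{-ct}).
\end{equation}
Only $n$ between $ct$ and $Ct$ contribute. For all of them we use
$\eta=e^{-\sigma t}$, with $\sigma$ small.

Let $\psi_1=\psi(\cdot-\tau_{\min}/2)$. Let $\psi_2\ge0$ be a smooth bump of integral
$1$ and width $\eta$ centred at $\tau_{\min}/2$. The function
$\Psi(s')=\int\psi_1(s)\psi_2(s-s')\,ds$ equals $\psi(s')+O(\eta)$ and has Lipschitz
norm at most $1$. By (\ref{e:smooth}) and Lemma~\ref{l:press} we may replace $a,\psi$ by
$\tilde a,\Psi$ at an exponentially small cost. Proposition~\ref{p:comp} applies to
$h=\tilde a\,\Psi(t_n-t)$. As in (\ref{e:fourier}), we are left with
\[
\frac{|M|}{(2\pi)^2}\int\hat\rho(\eps\nu)
\sum_n\av{F_\nu\cdot F'_\nu\circ f^n\cdot\Psi(t_n-t)}d\nu .
\]

Define observables of the flow by $\mathbf F(\Phi_sy)=F_\nu(y)\psi_1(s)$ and
$\mathbf F'(\Phi_sy)=F'_\nu(y)\psi_2(s)$ for $0\le s<\tau(y)$. They vanish near
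collisions and near grazing flights, and their Lipschitz norms are at most
$\eta^{-C}(1+|\nu|)$. The Liouville measure is $dm=d\mu\,ds/\av{\tau}$. Therefore the
sum over $n$ is exactly $\av{\tau}\int\mathbf F\cdot\mathbf F'\circ\Phi_t\,dm$. By (M2)
it equals
\[
\frac{\av{F_\nu}\av{F'_\nu}}{\av{\tau}}\int\psi
+O\big(\eta^{-C}(1+|\nu|)^2\theta_0^t\big).
\]
Integrating over $\nu$ and taking $\sigma$ small proves (\ref{e:flowsmooth}).

To deduce (\ref{e:hoa}) we may assume $a\ge0$. Enclose $1_I$ between two functions of
Lipschitz norm $O(e^{ct/2})$ whose integrals are $|I|+O(e^{-ct/2})$. Split these into
boundedly many pieces of short support, and apply (\ref{e:flowsmooth}). This proves
part (i) of Theorem~\ref{t:flow}.

For $a=\tau$, part (i) shows that
\[
\mathcal N(t)=\sum_{\ell T_p\le t}\frac{T_p}{|\Lambda_p|^\ell}
=t+\text{const}+O(e^{-ct}).
\]
For $\operatorname{Re}s>0$ the logarithmic derivative of $1/\zeta(1,s,0)$ is
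$\int e^{-st}d\mathcal N(t)$. This is $1/s$ plus a function holomorphic in
$\operatorname{Re}s>-c$, which proves part (ii).

\subsection{Diffusion}

Let $a$ be the displacement of part (iii). Time reversal gives $\av{a}=0$ and
$Z_n(a)=0$. Hence at $s=\beta=0$,
\[
-\partial_\beta^2(1/\zeta)=\frac1\zeta\sum_{n\ge1}z^n\Sigma_n,\qquad
\Sigma_n=\sum_{j\bmod n}Z_n(a\cdot a\circ f^j).
\]
Choose $\kappa$ with $\|a\|_\kappa<\infty$. Then
$\|a\cdot a\circ f^j\|_\kappa\le C\kappa^{-|j|}$. If $\sigma'$ is small,
(\ref{e:main}) shows that the terms with $|j|\le\sigma'n$ equal
$\av{a\cdot a\circ f^j}$ up to uniformly exponentially small errors.

For $\sigma'n<j<n-\sigma'n$, apply Proposition~\ref{p:comp} to a constant multiple of
$h=a\cdot a\circ f^j$. Expand as in (\ref{e:fourier}), and use (M3) with
$\av{a}=0$. This gives
\[
|Z_n(a\cdot a\circ f^j)|\le e^{o(n)}\eta^\alpha+\eta^{-C}\theta_0^{\sigma'n},
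\]
which is exponentially small for $\eta=e^{-\sigma n}$ and $\sigma$ small.

The correlations $\av{a\cdot a\circ f^j}$ decay exponentially by (M3). So $\Sigma_n$
converges exponentially to $2D\av{\tau}$. The argument following (\ref{e:gen}) now
proves part (iii). \qed

\section{Accelerated expansions}
\label{s:acc}

Write $F(z)=1/\zeta(z)=\sum_jf_jz^j$, and let $F_N$ be its Taylor polynomial of degree
$N$. The scheme of ref.~\cite{NDC} uses the sum rule $F(1)=0$ to replace the estimate
$F_N'(1)$ of $F'(1)$ by $F_N'(1)-(N+1)F_N(1)$. Let $e_N$ and $e_N^{\rm acc}$ be the
errors of the two estimates. The guess made there is that
$q_N=e_N^{\rm acc}/e_N$ is of order $1/N$. Theorem~\ref{t:map} lets us prove a precise
form of it.

\begin{proposition}
On every dispersing table,
\begin{equation}\label{e:acc}
e_N^{\rm acc}=(N+1)\sum_{j>N}\frac{e_j}{j(j+1)} .
\end{equation}
Let $\theta<\vartheta<1$. Every bound $|e_N|\le C_0\vartheta^N$ valid for all $N$
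implies
\[
|e_N^{\rm acc}|\le\frac{\vartheta}{(1-\vartheta)(N+2)}\,C_0\vartheta^N .
\]
Unless $F$ is a polynomial, $|q_N|\le\vartheta/\big((1-\vartheta)(N+2)\big)$ for
infinitely many $N$.
\end{proposition}

\begin{proof}
By Theorem~\ref{t:map}, $F(1)=0$ and all the series below converge absolutely. We have
$e_N=\sum_{j>N}jf_j$ and $e_N^{\rm acc}=\sum_{j>N}(j-N-1)f_j$. Substituting
$f_j=(e_{j-1}-e_j)/j$ and summing by parts gives (\ref{e:acc}). Hence
$|e_N^{\rm acc}|\le(N+2)^{-1}\sum_{j>N}|e_j|$, which gives the second assertion.

The sequence $|e_j|\vartheta^{-j}$ tends to zero. Unless it vanishes eventually, there
are infinitely many $N$ at which it is positive and at least as large as all its later
terms. The bound on $q_N$ holds at these $N$.
\end{proof}

We do not claim the bound on $q_N$ for every $N$, since the denominator $e_N$ may be
accidentally small.

\section{Conclusion}

We have established two things. (i) On every dispersing table in the sense of
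sect.~\ref{s:def}, the periodic orbit sum rules hold, and the cycle expansions of
averages and of the Lyapunov exponent converge exponentially, however the symbolic
dynamics is pruned. (ii) On smooth tables the same is true of the continuous time sum
rule and of the diffusion constant, and the zeta function of the flow extends beyond
its leading zero. In addition, the factor $1/N$ gained by the acceleration scheme is
now a theorem for the envelope of the errors.

The rates given by the proof are far from optimal, and we have treated the full table
without symmetry reduction. It remains open to continue the zeta functions far enough
to identify their further zeros with the Ruelle resonances.

\appendix

\section{Stability and separation of orbits}
\label{a:geom}

We recall why there are $L$ and $\tau_*>0$ such that any $L$ successive flights include
a {\em long} one, of length at least $\tau_*$. A run of very short flights stays near
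one corner and alternates between its two walls. Each collision increases the
component of the velocity along the bisector of the corner by at least $c\cos\vp_j$.
Transversality gives
$\cos\vp_j+\cos\vp_{j+1}\ge|\nn_j\wedge\nn_{j+1}|\ge c$. The run therefore has bounded
length.

\begin{proof}[Proof of Lemma~\ref{l:two}]
Primes refer to the second orbit. Put $e=|\delta v_j|$, $h=|\delta q_{j+1}|$,
$\gamma=\cos\vp_{j+1}+\cos\vp'_{j+1}$ and $E^-=\delta q_{j+1}\cdot\delta v_j$. The
velocities are unit vectors, so free flight gives
\[
E^--E_j=\tfrac12(\tau_j+\tau_j')e^2 .
\]
At the collision, $v_{j+1}=v_j+2\cos\vp_{j+1}\nn_{j+1}$. Positive curvature gives
$\delta q_{j+1}\cdot\nn_{j+1}\ge ch^2$ and $-\delta q_{j+1}\cdot\nn'_{j+1}\ge ch^2$.
Hence $E_{j+1}-E^-\ge c\gamma h^2$. This proves (a), with $\gamma$ in place of
$\cos\vp_{j+1}$.

The reflection law gives $|\delta v_{j+1}|\le e+Ch$. The normal turns by less than
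$\pi/4$ along a wall, so
\begin{equation}\label{e:A1}
h\le C|\nn_{j+1}\wedge\nn'_{j+1}|
\le C(|\nn_{j+1}\cdot v_j|+|\nn'_{j+1}\cdot v_j|)\le C(\gamma+e).
\end{equation}

Let $y$ be the component of $\delta q_{j+1}$ orthogonal to $v_j$. Flights are bounded,
so $|y|\le Cd_j$. Also $y=\pm\int\nn\cdot v_j\,dr$, the integral being taken between the
two collision points. On this arc $\nn$ is a nonnegative combination of $\nn_{j+1}$ and
$\nn'_{j+1}$, and the integral of each coefficient is comparable to $h$. Therefore
\begin{equation}\label{e:A2}
c\gamma h-Ceh\le|y|\le Ch(\gamma+e).
\end{equation}
The lower bound gives $\gamma h\le Cd_j$, and then (\ref{e:A1}) gives $h^2\le Cd_j$. This
proves (b).

Since $\delta v_j\cdot v_j=e^2/2$, the upper bound in (\ref{e:A2}) gives
$|E^-|\le C(\gamma h^2+e^2)$. By (\ref{e:A1}), $h^3\le C(\gamma h^2+e)$. If flight $j$ is
long, it follows that
\[
|E^-|\le C(E_{j+1}-E_j),\qquad d_{j+1}\le C(E_{j+1}-E_j)^{1/6}.
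\]

The first inequality shows that some number between $E_i$ and $E_{i+L}$ has modulus at
most $C(E_{i+L}-E_i)$. Consequently the increasing sequence $E_i$ shrinks in modulus by
a fixed factor every $L$ steps while it is negative, and grows by a fixed factor while
it is positive. It is bounded, so
\[
-C\lambda^i\le E_i\le C\lambda^{n-i}.
\]
The second inequality, followed by at most $L$ applications of (b), gives
$d_i\le C(E_i-E_{i-L})^{\alpha_0}$ for $i\ge L$, with $\alpha_0=2^{-L}/6$. Together these
prove (c); for $i<L$ the bound on $d_i$ is trivial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:wt}]
The matrices $N_n$ have nonnegative entries and diagonal entries at least $1$. With
$B'_m=B_m\circ f^n$, matrix multiplication gives
\begin{equation}\label{e:B}
B_{n+m}\ge B_n+B'_m+\frac{2K_{\min}}{\cos\vp_n}B_nB'_m .
\end{equation}
So $1/g_n$ is supermultiplicative, and $B_n\ge t_n\ge\tau_*$ for $n\ge L$. Part (a)
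follows.

For (b), cut the orbit at all $j\in[L,n-L]$ in one residue class modulo $L$. Then
(\ref{e:B}) gives $1/g_n\ge c^n\prod_j1/\cos\vp_j$, with the product over that class.
Take the geometric mean over the $L$ classes.

By (\ref{e:Df}), $|\operatorname{tr}Df^n|\ge2K_{\min}B_n$. At a fixed point,
$\Delta_n=|\Lambda|(1-1/\Lambda)^2$. These facts and (a) give (c).

For (d), the map $x\mapsto(r_0,r_n)$ is injective on each $[w]$. Indeed, equal images
give $E_0=E_n=0$, and then $\delta v_0=0$ by Lemma~\ref{l:two}(a). By (\ref{e:Df}) its
Jacobian has modulus $B_n/(\cos\vp_0\cos\vp_n)\ge B_n$. Hence
$\int_{[w]}B_n\,d\mu\le C$, and we sum over the itineraries.
\end{proof}

\section{Itineraries issuing from a small set}
\label{a:small}

We prove Lemma~\ref{l:small} in three steps. The first two are versions, adapted to
sets rather than unstable curves, of the complexity and expansion estimates of
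refs.~\cite{CM,DST}.

\medskip\noindent{\bf Step 1.} {\em Given $m$ and $\gamma>0$, the points of a
sufficiently small set on one wall that satisfy $\cos\vp_j\ge\gamma$ for
$0\le j\le m$ have at most $2(m+1)$ different $m$-itineraries.}

Otherwise, by compactness, there is a point $z$ such that more than $2(m+1)$
itineraries $w$ each contain a sequence of such points $y_i\to z$. Since $[w]$ is open
we may take $y_i\ne z$, and we may assume that $(y_i-z)/|y_i-z|$ converges to a vector
$V$. The orbits of the $y_i$ converge to a limit orbit of $z$. Its collisions are
transversal, but it may have flights of zero length at corners. The branch of $f^m$
belonging to $w$ extends smoothly to a neighbourhood of $z$, by reflection in the full
boundaries of the scatterers, and (\ref{e:Df}) holds for the extension.

Let $\xi$ be the Jacobi field of $V$ along the limit orbit. At each collision
$\dot\xi$ jumps by a positive multiple of $\xi$. So $\xi$ vanishes at most once, and
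has opposite signs before and after its zero.

For each collision $j$ that ends a flight of positive length, let $\sigma_j$ be the sign
of $(-1)^j(r_j(y_i)-r_j(z))$, counting zero as positive. Along a subsequence it does
not depend on $i$. It agrees with the sign of $\xi(t_j)$ whenever $\xi(t_j)\neq0$. The
times $t_j$ in question are distinct. Hence there are a sign $\sigma$ and an index
$j_*\in\{0,\dots,m\}$ such that $\sigma_j=\sigma$ for $j\le j_*$ and
$\sigma_j=-\sigma$ for $j>j_*$.

The pair $(\sigma,j_*)$ determines $w$. Suppose the walls up to time $j-1$ are known.
Then so is the limit orbit up to that time, and $q_j$ is the first point at which the
outgoing ray enters the interior of a scatterer. There are three possibilities.
\begin{itemize}
\item If $q_j$ is not a vertex, it determines the wall.
\item If it is a vertex reached in zero time, the wall is the other wall of that corner.
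\item If it is a vertex reached in positive time, one wall ends there and one begins.
The sign $\sigma_j$ decides between them.
\end{itemize}
There are only $2(m+1)$ pairs $(\sigma,j_*)$, a contradiction.

\medskip\noindent{\bf Step 2.} {\em There are $m_0\ge2L$ and $\delta_0>0$ such that
$W_{m_0}(Y)\le\frac12$ for every set $Y$ of diameter at most $\delta_0$ on one wall.}

By Lemma~\ref{l:wt}(a), the points with $\cos\vp_j<\gamma$ for some $j\in[L,m_0-L]$
contribute at most $CJ^{m_0}\gamma$. Sort the other points by their $L$-itineraries. By
Lemma~\ref{l:two}(b), the image of each class under $f^L$ is as small as we wish if
$\delta_0$ is small. Step 1 then applies to the next $m_0-2L$ flights. These points
therefore contribute at most $CJ^{2L}(m_0+1)\lambda^{m_0}$. Choose first $m_0$, then
$\gamma$, then $\delta_0$.

\medskip\noindent{\bf Step 3.} Let $Y$ have diameter at most $\delta$, and put
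$\varsigma=2^{-L-1}$. Let $Y'$ be the part of $Y$ on which
$\prod_{j=L}^{m-L}\cos\vp_j\ge\delta^{\varsigma}$. By Lemma~\ref{l:wt}(b),
\[
W_m(Y\setminus Y')\le(CJ)^m\delta^{\varsigma/L}.
\]

Take two points of $Y'$ with the same $i$-itinerary, where $i\le m-L$. Use the square
root bound of Lemma~\ref{l:two}(b) for the first $L$ flights and the linear bound
afterwards. This gives $d_i\le C^m\delta^{2\varsigma}\delta^{-\varsigma}$.

Let $m=\lfloor c_1\log(1/\delta)\rfloor$ with $c_1$ small. Then the first contribution
is at most a positive power of $\delta$, and $d_i\le\delta_0$ for small $\delta$. Step 2
can now be applied at the start of each block of $m_0$ flights. Submultiplicativity
gives
\[
W_m(Y')\le J^{m_0}\,2^{-\lfloor m/m_0\rfloor},
\]
which is again at most a constant times a positive power of $\delta$. \qed

\end{document}
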